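# GALOIS GROUPS WITH RAMIFICATION IN A GIVEN SET OF PRIMES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $S$ be an arbitrary set of primes of a number field $k$. We show that if every finite abelian group is the Galois group of an extension of $k$ unramified outside $S$, then so is every finite nilpotent, supersolvable or metabelian group. No density or reciprocity condition on $S$ is needed. As a consequence of the method, a finite 2-group generated by involutions is the Galois group of an unramified extension of every quadratic field with sufficiently many ramified primes.

## 1. Introduction

Let $k$ be a number field and $S$ a set of finite primes of $k$. Denote by $G_S$ the Galois group of the maximal extension of $k$ in which no finite prime outside $S$ ramifies, and by $G_S(p)$ its maximal pro-$p$ quotient. For a prime power $e$, put

$$S(e)=\{\mathfrak q\in S : N\mathfrak q\equiv 1 \bmod e\}.$$

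The inverse Galois problem with restricted ramification asks for the finite quotients of $G_S$ when $S$ is given (see [6]). Class field theory describes the abelian quotients. Little is known about the others, even about those of prime power order.

The theorems of Scholz and Reichardt [15, Ch. 2] and of Shafarevich [13, §9.6] realize all solvable groups, but the ramified primes are chosen in the course of the construction. Each new prime is supplied by Chebotarev's theorem, subject to conditions which depend on the earlier ones. A set $S$ given in advance may contain no prime satisfying these conditions. For the same reason, the structure theory of $G_S$ for infinite $S$ assumes that $S$ has density one, or is at least stable in the sense of Ivanov [8].

For an arbitrary set with $S(p)$ large, the basic result is that of Golod and Shafarevich [4]: the group $G_S(p)$ is infinite. By a theorem of Zelmanov [16], every finite $p$-group is then a quotient of some open subgroup of $G_S(p)$. This does not tell us which groups are quotients of $G_S(p)$ itself. We are thus led to the following question.

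> *For which sets $S$ is every finite nilpotent group a quotient of $G_S$?*

We show that the obvious necessary condition is sufficient: $S(e)$ must be infinite for every prime power $e$. The same condition suffices for all supersolvable and all metabelian groups. For $k=\mathbb Q$, for instance, any sequence of primes $q_n\equiv 1 \bmod n!$ will do, however fast it grows.

There is a parallel question for class field towers. Genus theory produces an unramified extension of type $(2,\dots,2)$ over *every* quadratic field with enough ramified primes, and Roquette and Zassenhaus [14] extended this to fields of any fixed degree. For nonabelian groups, earlier work either constructs the base field to suit the group [9], [12], or gives criteria in terms of residue symbols for special families of metabelian groups [1], [10]. We show that the statement from genus theory holds for all 2-groups generated by involutions.

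The proofs start from a presentation of the kind found by Koch [11, Ch. 11] and, in class two, by Fröhlich [3]. Its relations involve words representing Frobenius elements, about which we assume nothing. Ramsey's theorem provides many primes on which these words all look alike. We divide these primes into blocks of $p$-power size and give all primes in a block the same inertia generator. The influence of each block on the Frobenius elements of the others then cancels.

Making obstructions cancel by mapping many generators onto few is the idea of Shafarevich's shrinking procedure, which uses the Chevalley–Warning theorem. The calculation with symmetric polynomials of low degree that we use instead is familiar from the theory of Boolean functions, cf. [2].

## 2. The Main Results

**Theorem 1.** *Let $k$ be a number field and $S$ any set of finite primes of $k$. The following assertions are equivalent:*

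i) *every finite abelian group is a quotient of $G_S$;*

ii) *$S(e)$ is infinite for every prime power $e$;*

iii) *every finite nilpotent group is a quotient of $G_S$;*

iv) *every finite group having an abelian normal subgroup with supersolvable quotient is a quotient of $G_S$.*

*The extensions in* iv) *can be chosen tamely ramified, and unramified at the infinite places.*

This will follow from a result on finite sets of primes.

**Theorem 2.** *Let $K/k$ be a Galois extension of number fields with group $\Delta$, and let $P\neq1$ be a finite $p$-group on which $\Delta$ acts. Let $g_1,\dots,g_m\in P\setminus\{1\}$ be such that*

(1) *the elements $\delta(g_j)$, for $\delta\in\Delta$ and $1\le j\le m$, generate $P$;*

(2) *for each $j$, the elements $\delta(g_j)$, $\delta\in\Delta$, commute with one another.*

*Let $e$ be the largest of the orders of the $g_j$, and let $a\ge0$. Then there is an integer $N$ with the following property.*

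*Let $S$ be any set of at least $N$ primes of $k$ which split completely in $K$ and have norm $\equiv1\bmod e$. Let $T$ be any set of at most $a$ finite primes of $k$. Then there is a Galois extension $L/k$ containing $K$ such that*

i) *$\operatorname{Gal}(L/k)\simeq P\rtimes\Delta$, compatibly with the projections onto $\Delta$;*

ii) *$L/K$ is ramified exactly above $m|P|$ primes of $S$, and each nontrivial inertia group of $L/K$ is conjugate in $P\rtimes\Delta$ to some $\langle g_j\rangle$;*

iii) *the infinite places of $K$ and the primes above $T$ split completely in $L/K$.*

For $\Delta=1$ condition (2) is empty, and we obtain

**Corollary 1.** *Let $P$ be a finite $p$-group generated by elements of order dividing $p^n$. There is an integer $N=N(k,P)$ such that $P$ is a quotient of $G_S$ whenever $S(p^n)$ has at least $N$ elements.*

We now turn to unramified extensions, by which we mean extensions unramified at all finite and infinite places. For a number field $F$, let $F=F^0\subseteq F^1\subseteq\cdots\subseteq F^\infty$ be its $p$-class field tower. Let $t_p(F)$ be the number of rational primes $q\equiv1\bmod p$ such that $p$ divides the ramification index of every prime of $F$ above $q$.

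**Theorem 3.** *Let $G$ be a finite $p$-group and let $n,i\ge1$. There is an integer $t$ with the following properties.*

(1) *If $G$ is generated by elements of order $p$, then every number field $F$ with $[F:\mathbb Q]\le n$ and $t_p(F)\ge t$ has an unramified extension with group $G$.*

(2) *For arbitrary $G$ and every such $F$, the field $F^i$ has an unramified extension with group $G$. So does some unramified cyclic extension of $F$ of degree $p$.*

(3) *For arbitrary $G$ and every integer $f$ with at least $t$ distinct prime factors $\equiv1\bmod p$, both $\mathbb Q(\zeta_f)$ and its maximal real subfield have an unramified extension with group $G$.*

For quadratic fields the hypothesis in (1) cannot be omitted. We write $\Phi(G)$ for the Frattini subgroup of $G$.

**Theorem 4.** *Let $G$ be a finite 2-group, and consider the assertions*

i) *$G$ is generated by involutions;*

ii) *every quadratic field with sufficiently many ramified primes has an unramified extension with group $G$.*

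*Then* i) *implies* ii). *If $\Phi(G)$ is central and elementary abelian, the two assertions are equivalent.*

In particular, a 2-group generated by involutions occurs over a set of quadratic fields of density one, both real and imaginary. Also, by Theorem 3(2), the class group of the Hilbert 2-class field of a quadratic field contains any given finite abelian 2-group as soon as enough primes ramify.

The bounds $N$ and $t$ are Ramsey numbers, and we do not estimate them. Condition (2) of Theorem 2 is essential to our proof, and we do not know whether Theorem 1 extends to all solvable groups. The group $\mathrm{SL}_2(\mathbb F_3)$, for example, is not covered.

## 3. Generators and Relations

We need a form of Koch's presentation which is valid for all sets of tame primes. The point is that the number of relations not of local type is bounded independently of the set. We include the proof.

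**Proposition 1.** *Let $K$ be a number field and $p$ a prime. For every sufficiently large finite set $\Sigma$ of places of $K$, containing the infinite places and those above $p$, there is an integer $h$ with the following property.*

*Let $R$ be a finite set of primes $v\notin\Sigma$ with $Nv\equiv1\bmod p$. Let $\Omega$ be the maximal pro-$p$ extension of $K$ which is unramified outside $R$ and completely split at $\Sigma$. For each $v\in R$, choose a prime of $\Omega$ above $v$ and a generator $\tau_v$ of its inertia group. Let $\mathcal F$ be the free pro-$p$ group on letters $x_v$, $v\in R$.*

*Then $x_v\mapsto\tau_v$ defines a surjection $\mathcal F\to\operatorname{Gal}(\Omega/K)$. Its kernel is generated, as a closed normal subgroup, by elements*

$$y_vx_vy_v^{-1}x_v^{-Nv}\qquad(v\in R),$$

*with suitable $y_v\in\mathcal F$, together with at most $h$ further elements.*

*Proof.* Let $V$ be the group of $\alpha\in K^\times$ such that $(\alpha)$ is the $p$-th power of an ideal. The group $V/K^{\times p}$ is finite. By Chebotarev's theorem, an element which is not a $p$-th power in $K$ fails to be one in infinitely many completions. Hence every $\Sigma$ containing a suitable finite set satisfies:

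a) the finite primes in $\Sigma$ generate the class group of $K$;

b) an element of $V$ which is a $p$-th power in $K_w$ for all $w\in\Sigma$ lies in $K^{\times p}$.

*Step 1: characters with prescribed ramification.* Let $C_K$ be the idele class group, and view $U=\prod_{v\notin\Sigma}\mathcal O_v^\times$ as a group of ideles with component 1 on $\Sigma$. Suppose $u\in U$ equals $\alpha z^p$, with $\alpha\in K^\times$ and $z$ an idele. Then $\alpha\in V$, and $\alpha$ is a $p$-th power at each place of $\Sigma$. By b), $\alpha\in K^{\times p}$, and so $u\in U^p$.

Thus $U/U^p$ embeds in the compact group $C_K/C_K^p$, and every continuous character of $U/U^p$ extends to that group. By class field theory this gives:

$(*)$ *Given characters $\chi_v:G_{K_v}\to\mathbb F_p$ for $v\notin\Sigma$, almost all unramified, there is a character $G_K\to\mathbb F_p$ which agrees with $\chi_v$ on the inertia group for every $v\notin\Sigma$.*

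*Step 2: the relations are local.* Put $Z=R\cup\Sigma$, and let $\mathcal G$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $Z$. Let $D_v$ be the maximal pro-$p$ quotient of $G_{K_v}$, and let $\mathcal D$ be the free pro-$p$ product of the $D_v$, $v\in Z$. Extending the chosen primes of $\Omega$, and choosing any places above $\Sigma$, we get a homomorphism $\pi:\mathcal D\to\mathcal G$. For $v\in R$ we have

$$D_v=\langle x_v,\varphi_v:\ \varphi_vx_v\varphi_v^{-1}=x_v^{Nv}\rangle,$$

where we take for $x_v$ a generator of inertia which maps to $\tau_v$.

Let $\mathcal D_0$ be the closed subgroup generated by the $x_v$, $v\in R$, and the $D_w$, $w\in\Sigma$. By a), every character $\mathcal G\to\mathbb F_p$ vanishing on $\pi(\mathcal D_0)$ is trivial. Hence $\pi(\mathcal D_0)=\mathcal G$.

We claim that $H^2(\mathcal G,\mathbb F_p)\to H^2(\mathcal D,\mathbb F_p)$ is injective. Let $E$ be a central extension of $\mathcal G$ by $\mathbb F_p$ whose class lies in the kernel. The map $G_K\to\mathcal G$ lifts to $E$ locally at each $v\in Z$ by assumption, and at each $v\notin Z$ because it is unramified there. The map

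$$H^2(G_K,\mathbb F_p)\to\prod_vH^2(G_{K_v},\mathbb F_p)$$

is injective, as one sees by restricting to $K(\mu_p)$ and using the Hasse principle for the Brauer group. Hence there is a global lift $\lambda:G_K\to E$.

For $v\notin Z$, the lift $\lambda$ maps inertia into $\mathbb F_p$. Since $\mathbb F_p$ embeds in a finite quotient of $E$, only finitely many primes ramify under $\lambda$. At each $v\notin Z$, the lift $\lambda$ differs from an unramified lift by a character. By $(*)$ we may therefore multiply $\lambda$ by a global character so that it becomes unramified outside $Z$. It then factors through $\mathcal G$ and splits $E$. This proves the claim.

*Step 3: counting the relations.* Let $\mathcal N=\ker\pi$. By Step 2 and the five-term exact sequence, $\mathcal N/\mathcal N^p[\mathcal N,\mathcal D]$ is isomorphic to the kernel of $\mathcal D/\Phi(\mathcal D)\to\mathcal G/\Phi(\mathcal G)$.

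Write $d(\cdot)$ for the minimal number of generators, and put $h=\sum_{w\in\Sigma}d(D_w)$. Then $d(\mathcal D)=2|R|+h$, while $d(\mathcal G)\ge|R|$ by $(*)$. So this kernel has dimension at most $|R|+h$.

For $v\in R$ choose $\tilde y_v\in\mathcal D_0$ with $\pi(\tilde y_v)=\pi(\varphi_v)$. The elements $\varphi_v^{-1}\tilde y_v$ lie in $\mathcal N$ and are independent modulo $\Phi(\mathcal D)$. Together with at most $h$ further elements, they therefore generate $\mathcal N$ as a closed normal subgroup.

Finally, $\operatorname{Gal}(\Omega/K)$ is obtained from $\mathcal G$ by killing the $D_w$ for $w\in\Sigma$. This turns $\tilde y_v$ into an element $y_v\in\mathcal F$. Eliminating the generators $\varphi_v$ gives the stated presentation. □

## 4. Words in Finite $p$-Groups

In this section $P$ is a nontrivial finite $p$-group and $b=|P|$.

**Lemma 1.** *Let $w$ be an element of the free pro-$p$ group on a finite set $X$. Choose $g_x\in P$ for each $x\in X$, and let $X_1,\dots,X_b$ be disjoint subsets of $X$. For $J\subseteq B=\{1,\dots,b\}$, let $f(J)\in P$ be the value of $w$ under the substitution*

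$$x\mapsto 1\ \text{ if }x\in X_i\text{ for some }i\notin J,\qquad x\mapsto g_x\ \text{ otherwise.}$$

*If $f(J)$ depends only on $|J|$, then $f(B)=f(\emptyset)$.*

*Proof.* Only finitely many homomorphisms to a finite group are involved, so we may assume that $w$ is an ordinary word.

Let $\mathfrak a$ be the augmentation ideal of $\mathbb F_p[P]$. It is nilpotent and has dimension $b-1$, whence $\mathfrak a^b=0$. Put $u_i=1$ if $i\in J$ and $u_i=0$ otherwise. A letter $x^{\pm1}$ with $x\in X_i$ takes the value $1+u_i(g_x^{\pm1}-1)$. Multiplying out, and collecting terms according to the set $I$ of indices $i$ for which $u_i$ occurs, we find

$$f(J)=\sum_{I\subseteq J}c_I,$$

where $c_I\in\mathfrak a^{|I|}$ does not depend on $J$. In particular $c_B=0$. By Möbius inversion,

$$0=\sum_{J\subseteq B}(-1)^{b-|J|}f(J)=\sum_{j=0}^b(-1)^{b-j}\binom bj f(\{1,\dots,j\}).$$

Since $b$ is a power of $p$, the terms with $0<j<b$ vanish, and $(-1)^b=-1$ in $\mathbb F_p$. Thus $f(B)-f(\emptyset)=0$. □

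**Proposition 2.** *Let $\Delta$ be a finite set, and let $m\geq1$ and $r\ge0$. There is an integer $N_0=N_0(P,\Delta,m,r)$ with the following property.*

*Let $S$ be a finite set with $|S|\ge N_0$, and let $\mathcal F$ be the free pro-$p$ group on letters $x_{s,\delta}$ $(s\in S,\ \delta\in\Delta)$. Choose arbitrary elements*

$$y_{s,\delta}\in\mathcal F,\qquad \rho_1,\dots,\rho_r\in\mathcal F,\qquad g_{j,\delta}\in P\quad(1\le j\le m).$$

*Then there are disjoint subsets $S_1,\dots,S_m$ of $S$, each with $b$ elements, such that the homomorphism $\psi:\mathcal F\to P$ defined by*

$$\psi(x_{s,\delta})=\begin{cases}g_{j,\delta}&\text{if }s\in S_j,\\ 1&\text{if }s\notin S_1\cup\dots\cup S_m\end{cases}$$

*satisfies*

(1) *$\psi(\rho_i)=1$ for all $i$;*

(2) *$\psi(y_{s,\delta})\in\langle g_{j,\varepsilon}:\varepsilon\in\Delta\rangle$ for all $s\in S_j$ and $\delta\in\Delta$.*

*Proof.* Fix a linear order on $S$, and let $U=\{s_1<\dots<s_n\}$ be a subset. Each array $\gamma=(\gamma_{i,\delta})\in P^{n\times\Delta}$ defines a homomorphism $\mathcal F\to P$, which sends $x_{s_i,\delta}$ to $\gamma_{i,\delta}$ and all other letters to 1. Define the *color* of $U$ to be the map

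$$P^{n\times\Delta}\longrightarrow P^{n\times\Delta}\times P^r$$

which assigns to $\gamma$ the images of the $y_{s_i,\delta}$ and of $\rho_1,\dots,\rho_r$ under this homomorphism.

The number of possible colors of $n$-element sets depends only on $n$, $P$, $\Delta$ and $r$. Apply Ramsey's theorem [5] successively for $n=1,\dots,mb$. If $N_0$ is large enough, we obtain a set $H\subseteq S$ with $mb$ elements such that the color of $U\subseteq H$ depends only on $|U|$.

Cut $H$ into consecutive intervals $S_1<\dots<S_m$ of length $b$. For $U\subseteq H$, let $\psi_U$ send $x_{s,\delta}$ to $g_{j,\delta}$ if $s\in U\cap S_j$, and to 1 if $s\notin U$. Thus $\psi=\psi_H$.

Let $U$ be a union of some of the intervals, possibly empty, and let $S_l$ be an interval not among them. Let $w$ be either one of the $\rho_i$, or an element $y_{s,\delta}$ with $s\in U$. Suppose $J,J'\subseteq S_l$ have the same size. Because $S_l$ is an interval, the increasing bijection $U\cup J\to U\cup J'$ is the identity on $U$ and maps $J$ onto $J'$. Hence $\psi_{U\cup J}$ and $\psi_{U\cup J'}$ are given by the same array. Since the two sets have the same color,

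$$\psi_{U\cup J}(w)=\psi_{U\cup J'}(w).$$

Lemma 1, applied to the $b$ sets of letters $\{x_{s',\varepsilon}:\varepsilon\in\Delta\}$ with $s'\in S_l$, now gives

$$\psi_{U\cup S_l}(w)=\psi_U(w).$$

We may therefore remove the intervals one at a time. Removing all of them gives $\psi_H(\rho_i)=\psi_\emptyset(\rho_i)=1$. For $s\in S_j$, removing all but $S_j$ gives $\psi_H(y_{s,\delta})=\psi_{S_j}(y_{s,\delta})$. The image of $\psi_{S_j}$ is $\langle g_{j,\varepsilon}:\varepsilon\in\Delta\rangle$, so (2) follows. □

## 5. Split Embedding Problems

*Proof of Theorem 2.* Choose $\Sigma$ and $h$ for $K$ as in Proposition 1, with $\Sigma$ stable under $\Delta$. Put

$$r=h+|\Delta|^2+a|\Delta|,\qquad N=N_0(P,\Delta,m,r)+a+|\Sigma|.$$

After discarding some primes, we may assume that $|S|=N_0(P,\Delta,m,r)$, and that $S$ contains no prime of $T$ and no prime below $\Sigma$.

Let $R$ be the set of primes of $K$ above $S$, and let $\Omega$ be the field of Proposition 1. Since $R$ and $\Sigma$ are stable under $\Delta$, the extension $\Omega/k$ is Galois. Put $\mathcal H=\operatorname{Gal}(\Omega/K)$. Choose a lift $\tilde\delta\in\operatorname{Gal}(\Omega/k)$ of each $\delta\in\Delta$, with $\tilde1=1$, and define $c(\delta,\varepsilon)\in\mathcal H$ by

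$$\tilde\delta\,\tilde\varepsilon=c(\delta,\varepsilon)\,\widetilde{\delta\varepsilon}.$$

For $s\in S$, choose a prime $\mathfrak P_s$ of $\Omega$ above $s$ and a generator $\tau_s\in\mathcal H$ of its inertia group. As $s$ splits completely in $K$, exactly one of the primes $\tilde\delta\mathfrak P_s$ lies above each prime of $K$ dividing $s$. Its inertia group is generated by $\tau_{s,\delta}=\tilde\delta\tau_s\tilde\delta^{-1}$.

Proposition 1 thus presents $\mathcal H$ as a quotient of the free pro-$p$ group $\mathcal F$ on letters $x_{s,\delta}\mapsto\tau_{s,\delta}$. The relations are

$$y_{s,\delta}\,x_{s,\delta}\,y_{s,\delta}^{-1}=x_{s,\delta}^{Ns},\tag{1}$$

where $Ns$ is the norm of $s$, and at most $h$ others.

Let $\rho_1,\dots,\rho_r\in\mathcal F$ be the following elements, padded with 1's if necessary:

- the other relators, at most $h$ in number;
- a preimage of each $c(\delta,\varepsilon)$;
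- a preimage of a Frobenius element for each prime of $K$ above $T$.

Apply Proposition 2 with $g_{j,\delta}=\delta(g_j)$, and let $\psi:\mathcal F\to P$ be the resulting homomorphism. It is surjective by the first hypothesis of the theorem, and it kills the $\rho_i$.

We check the relations (1). If $s$ lies in no $S_j$, both sides map to 1. If $s\in S_j$, then $\psi(x_{s,\delta})$ and $\psi(y_{s,\delta})$ lie in the abelian group $\langle\varepsilon(g_j):\varepsilon\in\Delta\rangle$. Also $\psi(x_{s,\delta})^{Ns-1}=1$, because $Ns\equiv1\bmod e$. So both sides map to $\psi(x_{s,\delta})$. Hence $\psi$ induces a surjection $\mathcal H\to P$, which we again call $\psi$.

Next we have

$$\tilde\delta\,\tau_{s,\varepsilon}\,\tilde\delta^{-1}=c(\delta,\varepsilon)\,\tau_{s,\delta\varepsilon}\,c(\delta,\varepsilon)^{-1}.$$

Since $\psi(c(\delta,\varepsilon))=1$, the image of this element is $\psi(\tau_{s,\delta\varepsilon})=\delta(\psi(\tau_{s,\varepsilon}))$. The $\tau_{s,\varepsilon}$ generate $\mathcal H$, so

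$$\psi(\tilde\delta\gamma\tilde\delta^{-1})=\delta(\psi(\gamma))\qquad\text{for all }\gamma\in\mathcal H.$$

The identity $\gamma\tilde\delta\cdot\gamma'\tilde\varepsilon=\gamma\,(\tilde\delta\gamma'\tilde\delta^{-1})\,c(\delta,\varepsilon)\,\widetilde{\delta\varepsilon}$ now shows that

$$\operatorname{Gal}(\Omega/k)\to P\rtimes\Delta,\qquad\gamma\tilde\delta\mapsto(\psi(\gamma),\delta)$$

is a continuous surjective homomorphism. Let $L$ be the fixed field of its kernel.

Assertion i) is clear, and ii) follows from the values of $\psi$ on the $\tau_{s,\delta}$. The infinite places split in $L/K$ because they lie in $\Sigma$. The primes above $T$ split because they are unramified in $\Omega/K$ and $\psi$ kills their Frobenius elements. This proves iii). □

## 6. Supersolvable Groups

Let $\mathcal C$ be the smallest class of finite groups with the following properties:

- $\mathcal C$ contains the trivial group and is closed under quotients;
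- if $\Delta\in\mathcal C$ acts on a finite $p$-group $P$ which is generated by $\Delta$-invariant abelian subgroups, then $P\rtimes\Delta\in\mathcal C$.

Treating one Sylow subgroup at a time, we see that $A\rtimes\Delta\in\mathcal C$ whenever $A$ is finite abelian and $\Delta\in\mathcal C$.

**Lemma 3.** *If $G$ has an abelian normal subgroup $A$ with $G/A$ supersolvable, then $G\in\mathcal C$.*

*Proof.* We use two standard facts, see [7, VI, §§8–9]. In a supersolvable group, the Sylow subgroup for the largest prime is normal. If $U/\Phi(U)$ is supersolvable, then so is $U$.

Suppose first that $G\ne1$ is itself supersolvable. By the Schur–Zassenhaus theorem, $G=P\rtimes\Delta$ with $P$ a nontrivial Sylow $p$-subgroup. By induction, $\Delta\in\mathcal C$. We show that $P$ is generated by $\Delta$-invariant cyclic subgroups.

The chief factors of $G$ are cyclic, so by Maschke's theorem $P/\Phi(P)$ has a basis of eigenvectors for $\Delta$. Let $g\Phi(P)$ be one of them, and view its character as a homomorphism $\chi:\Delta\to\mu_{p-1}\subset\mathbb Z_p^\times$. Power maps commute with automorphisms, so

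$$\delta*x=\delta(x)^{1/\chi(\delta)}$$

defines an action of $\Delta$ on the set $P$. It suffices to find a fixed point in $g\Phi(P)$.

Put $P_1=P$ and $P_{i+1}=P_i^p[P_i,P]$, so that $P_2=\Phi(P)$. Suppose that $g$ is fixed modulo $P_i$, where $i\ge2$, and calculate in $P/P_{i+1}$. The subgroup $Z=P_i/P_{i+1}$ is central and elementary abelian, and $\delta*(gz)=(\delta*g)(\delta*z)$ for $z\in Z$. Thus $\Delta$ acts on $gZ$ by affine maps over $\mathbb F_p$. Since $p\nmid|\Delta|$, averaging over $\Delta$ gives a fixed point in $gZ$. Induction on $i$ now gives a fixed point in $g\Phi(P)$. Hence $G\in\mathcal C$.

In the general case, choose a subgroup $U$ minimal subject to $G=AU$. By minimality, $U\cap A$ lies in every maximal subgroup of $U$. Hence $U/\Phi(U)$ is a quotient of $G/A$, and $U$ is supersolvable. Now $G$ is a quotient of $A\rtimes U\in\mathcal C$. □

**Proposition 3.** *Suppose that $S(e)$ is infinite for every prime power $e$. Let $G\in\mathcal C$, and let $e_1,\dots,e_a$ be prime powers. Then there is a tamely ramified extension $L/k$ with group $G$, unramified at all places outside $S$, in which infinitely many primes of each $S(e_i)$ split completely.*

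*Proof.* We show that the groups for which the assertion holds, for all choices of $e_1,\dots,e_a$, have the properties defining $\mathcal C$. The assertion holds for the trivial group and passes to quotients.

Assume that it holds for $\Delta$, and let $G=P\rtimes\Delta$ with $P\ne1$ generated by $\Delta$-invariant abelian subgroups. The nontrivial elements $g_1,\dots,g_m$ of these subgroups satisfy the hypotheses of Theorem 2. Let $e$ be the largest of their orders.

Choose an extension $K/k$ with group $\Delta$ as in the proposition, for the list $e,e_1,\dots,e_a$. Let $N$ be the integer given by Theorem 2; it does not depend on $T$. Choose a set $S'$ of $N$ primes of $S(e)$ which split completely in $K$.

By Hermite's theorem, only finitely many Galois extensions of $k$ of degree at most $|G|$ contain $K$ and are unramified over $K$ outside the primes above $S'$. Let $M$ be their compositum. For each $i$, infinitely many primes of $S(e_i)$ split completely in $K$. Among them there is an infinite set $T_i$ of primes which are unramified in $M$ and have the same Frobenius class in $\operatorname{Gal}(M/k)$.

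Let $T$ consist of one prime from each $T_i$, and apply Theorem 2 to $S'$ and $T$. We obtain an extension $L/k$ with group $G$ and the required ramification. The primes of $T$ split completely in $L$. Since $L\subseteq M$, so do all primes of each $T_i$. □

*Proof of Theorem 1.* Lemma 3 and Proposition 3 show that ii) implies iv), together with the last assertion of the theorem. Clearly iv) implies iii), and iii) implies i).

Assume i), and suppose that $S(p^n)$ is finite for some $n\ge1$. Consider an extension with group $A=(\mathbb Z/p^n)^r$ in which no finite prime outside $S$ ramifies. Let $\mathfrak q\in S\setminus S(p^n)$ be a prime not above $p$. Its inertia group has order dividing $N\mathfrak q-1$, so it is killed by $p^{n-1}$ and lies in $pA$.

The fixed field of $pA$ therefore has group $(\mathbb Z/p)^r$ and is unramified outside a finite set independent of $r$. This is impossible for large $r$, by Hermite's theorem. Thus i) implies ii). □

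## 7. Fields with Many Ramified Primes

We need a construction with wreath products. For $p=2$, the group in part (1) is the one used by König, Neftin and Sonn [12, §3]. We write $[x,y]=x^{-1}y^{-1}xy$.

**Lemma 4.** *Let $G$ be a finite $p$-group and $E$ an elementary abelian $p$-group. Let $B=G^E$ be the base group of $G\wr E$, and let $W$ be the subgroup of $G\wr E$ generated by the conjugates of $E$.*

(1) *If $|E|=p$, then $W\cap B$ has index $p$ in $W$ and maps onto $G$.*

(2) *If $|E|=p^2$, then the commutator subgroup $W'$ is contained in $B$ and maps onto $G$.*

*Proof.* We use the homomorphism $B\to G$ given by evaluation at $1\in E$. For $g\in G$, let $u\in B$ take the value $g$ at 1 and the value 1 elsewhere. Let $1\ne\sigma\in E$. Then $[u,\sigma]=(u^{-1}\sigma^{-1}u)\sigma$ lies in $W\cap B$, is supported on $\langle\sigma\rangle$, and has value $g^{-1}$ at 1. This proves (1).

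In case (2), we have $W'\subseteq B$ because $E$ is abelian. Choose $\tau\in E\setminus\langle\sigma\rangle$. The conjugate of $[u,\sigma]$ by $\tau$ is supported outside $\langle\sigma\rangle$. Hence $[[u,\sigma],\tau]\in W'$ has value $g$ at 1. □

*Proof of Theorem 3.* We may assume $G\ne1$, and may find $t$ separately for each assertion.

(1) Apply Theorem 2 with $K=k=\mathbb Q$ and $P=G^n$, using generators of order $p$. Take for $S$ the set of primes counted by $t_p(F)$. If $t_p(F)\ge N$, we get linearly disjoint totally real fields $L_1,\dots,L_n$, each with group $G$. They are ramified only in $S$, tamely, with ramification indices dividing $p$.

The subfields $F\cap L_j$ of $F$ are linearly disjoint, and $[F:\mathbb Q]<2^n$. Hence $F\cap L_j=\mathbb Q$ for some $j$. Then $FL_j/F$ has group $G$. It is unramified at the finite primes by Abhyankar's lemma, and at the infinite places because $L_j$ is totally real.

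(2) Put $W_0=G$, and let $W_j$ be obtained from $W_{j-1}$ by Lemma 4(2). Then $W_i$ is generated by elements of order $p$, and its $i$-th derived subgroup maps onto $G$.

By (1), $\operatorname{Gal}(F^\infty/F)$ maps onto $W_i$ if $t_p(F)$ is large enough. Its $i$-th derived subgroup is $\operatorname{Gal}(F^\infty/F^i)$, which therefore maps onto $G$. The second assertion follows in the same way from Lemma 4(1).

(3) Let $W$ be as in Lemma 4(2). Apply Theorem 2 over $\mathbb Q$ to $P=W$, taking as generators the conjugates of the nontrivial elements of $E$. Take for $S$ the prime factors of $f$ which are $\equiv1\bmod p$. Let $L$ be the resulting totally real field, and let $L_0$ be the fixed field of $W'$.

The inertia groups meet $W'\subseteq B$ trivially, so $L/L_0$ is unramified. The field $L_0$ is real, abelian, and tamely ramified only at primes dividing $f$. Hence $L_0\subseteq\mathbb Q(\zeta_f)^+$.

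Let $F$ be $\mathbb Q(\zeta_f)$ or $\mathbb Q(\zeta_f)^+$. Since $L_0$ is the maximal abelian subfield of $L$, we have $F\cap L=L_0$. Thus $FL/F$ is unramified with group $W'$, and $W'$ maps onto $G$. □

*Proof of Theorem 4.* For a quadratic field $F$, the number $t_2(F)$ counts the odd ramified primes. So i) implies ii) by Theorem 3(1).

Now let $\Phi(G)$ be central and elementary abelian, and assume ii). Fix an odd prime $q_0$ and put $q_0^*=(-1)^{(q_0-1)/2}q_0$. By Dirichlet's theorem and quadratic reciprocity, for every $n$ there are further primes $q_1,\dots,q_n\equiv1\bmod4$ with

$$(q_0/q_i)=-1,\qquad(q_j/q_i)=+1\qquad(1\le i,j\le n,\ i\ne j).$$

Let $F=\mathbb Q(\sqrt{q_0^*q_1\cdots q_n}\,)$, which is real or imaginary according to the choice of $q_0$. Let $\Omega$ be the maximal pro-2 extension of $F$ unramified at the finite primes. Put $\Gamma=\operatorname{Gal}(\Omega/\mathbb Q)$ and $U=\operatorname{Gal}(\Omega/F)$. For large $n$, the group $G$ is a quotient of $U$.

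The fixed field of $\Phi(\Gamma)$ is the genus field $\mathbb Q(\sqrt{q_0^*},\sqrt{q_1},\dots,\sqrt{q_n}\,)$. Hence $\Gamma$ is generated by involutions $x_0,\dots,x_n\notin U$, where $x_i$ generates an inertia group above $q_i$. In particular $\Phi(\Gamma)=\Gamma'$.

For $i\ge1$, a Frobenius element at the same prime commutes with $x_i$, and by the choice of the symbols it lies in $x_0\langle x_i\rangle\Gamma'$. Setting $u_i=x_0x_i$, we therefore have

$$u_i^2=[x_0,x_i]\in[\Gamma',\Gamma].$$

The elements $u_1,\dots,u_n$ generate $U$, and $x_0$ inverts each of them. Thus $\Gamma/\Phi(U)$ is abelian. As $\Phi(U)\subseteq\Phi(\Gamma)=\Gamma'$, we get $\Gamma'=\Phi(U)$.

Put $\Lambda=\Phi(U)^2[\Phi(U),U]$. The group $\Phi(U)/\Lambda$ is generated by the classes of the $u_i^2$ and the $[u_i,u_j]$, and these classes are fixed by $U$ and by $x_0$. Hence $[\Gamma',\Gamma]\subseteq\Lambda$, and so $u_i^2\in\Lambda$ for all $i$.

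By the hypothesis on $\Phi(G)$, every surjection $U\to G$ kills $\Lambda$. The images of the $u_i$ therefore have order at most 2, and they generate $G$. □
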